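\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\NL}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Analytic self-conformal measures without separation]{Dimension and absolute continuity of analytic self-conformal measures without separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

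\begin{abstract}
Let $\Phi$ be a real-analytic IFS on an interval ($d=1$) or a holomorphic IFS on a bounded planar domain ($d=2$). Assume that $\Phi$ has no common fixed point, is not conjugate to an IFS of M\"obius maps and, if $d=2$, preserves no real-analytic curve. We prove that every associated self-conformal measure has dimension $\min\{d,h/\chi\}$, where $h$ is the random walk entropy and $\chi$ is the Lyapunov exponent, and that it is absolutely continuous whenever $h>d\chi$. No separation, transversality or algebraicity is assumed. In particular, the exact overlaps conjecture holds for these systems. The main step is to show that they are automatically exponentially separated in a measure-theoretic sense.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\Phi=\{\vp_i\}_{i\in\Lambda}$ be a finite iterated function system (IFS) of conformal contractions in $\R^d$, with attractor $K$. A positive probability vector $p$ determines the self-conformal measure $\mu=\sum_ip_i\cdot\vp_i\mu$, which is exact dimensional \cite{FH}. For a word $u=i_1\dots i_n$ put $\vp_u=\vp_{i_1}\circ\dots\circ\vp_{i_n}$. The random walk entropy and the Lyapunov exponent are
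\[
h=\lim_{n\to\infty}\frac1nH(\vp_u),\qquad\chi=-\sum_ip_i\int\log|\vp_i'|\,d\mu,
\]
where $H(\vp_u)$ is the Shannon entropy of the random map $\vp_u$ when $u$ has law $p^n$. All logarithms are natural. If $\Phi$ has no exact overlaps, that is, if distinct words give distinct maps, then $h=H(p)$.

Two statements are expected to hold unless there is a visible obstruction:
\begin{gather}
\dim\mu=\min\{d,h/\chi\},\label{eq:dim}\\
\mu\text{ is absolutely continuous if }h>d\chi.\label{eq:ac}
\end{gather}
The first, for systems without exact overlaps, is known as the exact overlaps conjecture.

Call $\Phi$ exponentially separated if, for some $c>0$ and infinitely many $n$, distinct words of length $n$ give maps at distance at least $c^n$. Under this hypothesis and suitable irreducibility conditions, \eqref{eq:dim} was proved by Hochman for similarities \cite{Ho1,Ho2}, by Hochman and Solomyak for real M\"obius maps \cite{HS}, by Rapaport for real-analytic maps \cite{Ra}, and by Feng and Rapaport for holomorphic maps \cite{FR}. Exponential separation is strictly stronger than the absence of exact overlaps \cite{Ba,BK}. Both \cite{Ra} and \cite{FR} raise the problem of replacing the former condition by the latter.

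For similarities of the line this was recently achieved by Kittle and Kogler \cite{KK} and, independently, in \cite{OA}. The case of Bernoulli convolutions had been settled by Varj\'u \cite{Va1}. The argument of \cite{KK} treats sums of independent random variables and relies on the commutativity of addition. For nonlinear analytic systems, progress has come from verifying exponential separation. B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT} and K\"aenm\"aki \cite{Ka} did so for open and dense sets of systems.

Less is known about \eqref{eq:ac}. It holds for almost every parameter in transversal families \cite{So,SSU}, and outside very small exceptional sets in certain self-similar families \cite{Sh}. There are also explicit examples with algebraic parameters \cite{Va2}. On the other hand, \eqref{eq:ac} fails for some self-similar measures without exact overlaps \cite{SV}.

In this paper we prove both \eqref{eq:dim} and \eqref{eq:ac} for every irreducible analytic system in dimension one or two that is not conjugate to a system of M\"obius maps.

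\subsection{Setup and the main result}

We treat two cases together.

In the case $d=2$, we are given a bounded domain $\Omega\subset\C$ and maps $\vp_i$ that are holomorphic and injective on a domain containing $\overline\Omega$. We require that $\vp_i(\overline\Omega)\subset\Omega$ and that $0<|\vp_i'|<1$ on $\overline\Omega$. We put $\KK=\C$.

In the case $d=1$, we are given real-analytic maps $\vp_i:[0,1]\to[0,1]$ with $0<|\vp_i'|<1$. We put $\KK=\R$, and let $\Omega$ be a thin complex neighbourhood of $[0,1]$ on which the conditions of the previous paragraph hold.

\begin{thm}\label{thm:main}
Let $\Phi$ be as above, and assume that
\begin{enumerate}[label={\rm(M\arabic*)}]
\item\label{M1} no point is fixed by all the maps $\vp_i$;
\item\label{M2} there is no holomorphic injection $\psi:\Omega\to\C$ for which all the maps $\psi\circ\vp_i\circ\psi^{-1}$ are restrictions of M\"obius maps;
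\item\label{M3} if $d=2$, then no embedded real-analytic curve (connected or not) that is closed in $\Omega$ is mapped into itself by all the $\vp_i$.
\end{enumerate}
Then, for every positive probability vector $p$,
\[
\dim\mu=\min\{d,h/\chi\}.
\]
Moreover, if $h>d\chi$, then $\mu$ is absolutely continuous with respect to Lebesgue measure on $\KK$, and its density belongs to $L^q$ for some $q>1$.
\end{thm}

Exact overlaps are allowed, and the maps may be transcendental. The threshold for absolute continuity is sharp, since $\dim\mu<d$ when $h<d\chi$. We do not decide absolute continuity when $h=d\chi$.

Conditions \ref{M1} and \ref{M3} are taken from \cite{FR}, and prevent $\mu$ from living on a point or on a curve. Some nonlinearity condition is needed for the second assertion, by the examples of \cite{SV}. Condition \ref{M2} is stronger than its counterpart in \cite{FR}, which excludes only conjugates of homothetic systems. Our proof makes essential use of the fact that $\Phi$ lies in no finite-dimensional Lie group, and it says nothing about similarities or M\"obius maps.

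\subsection{Self-conformal sets}

Let $s(\Phi)$ be the zero of the pressure function $s\mapsto\lim_n\frac1n\log\sum_{u\in\Lambda^n}\sup_\Omega|\vp_u'|^s$.

\begin{cor}\label{cor:sets}
Suppose that $\Phi$ satisfies \ref{M1}--\ref{M3} and has no exact overlaps. Then $\dim_HK=\min\{d,s(\Phi)\}$. If $s(\Phi)>d$, then $K$ has positive Lebesgue measure.
\end{cor}

\subsection{An explicit family}

The hypotheses of Theorem \ref{thm:main} are qualitative, and can often be checked by function theory. Here is a nonlinear analogue of Bernoulli convolutions that has no exceptional parameters.

\begin{cor}\label{cor:log}
Let $1<a<b<2-\log2$, and let $c_1,c_2,\dots$ be independent and uniformly distributed on $\{a,b\}$. Then the law of
\[
\log(c_1+\log(c_2+\log(c_3+\cdots)))
\]
is absolutely continuous.
\end{cor}

\subsection{Automatic separation}

Write $\NL f=f''/f'$. For a left-infinite word $\omega=\dots\omega_2\omega_1$, the functions $\NL\vp_{\omega_n\dots\omega_1}$ converge on $\Omega$ to a holomorphic function $\Xi_\omega$. These limits form the attractor of the dual IFS of \cite{BKT}. They are the nonlinearities of the limit geometries used in \cite{MY}. It is shown in \cite{BKT,Ka} that strong separation of the dual IFS implies exponential separation of $\Phi$. We prove that measure-theoretic versions of both properties always hold. Below, $I(\cdot\,;\cdot)$ denotes mutual information, and the letters of a random word are independent with law $p$.

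\begin{thm}\label{thm:dual}
Suppose that $\Phi$ satisfies \ref{M1} and \ref{M2}.
\begin{enumerate}[label={\rm(\alph*)}]
\item We have $I(\omega_1;\Xi_\omega)=h$. In particular, if there are no exact overlaps, then $\omega\mapsto\Xi_\omega$ is injective on a set of full measure.
\item For every $\ep>0$ there are $B,c>0$ with the following property. For all large $n$ there is a set $\mathcal U_n\subset\Lambda^n$ of probability at least $1-e^{-cn}$ such that, for every function $g:\Omega\to\C$,
\[
\PP\Big\{u\in\mathcal U_n:\ \sup_\Omega|\vp_u-g|\le e^{-Bn}\Big\}\le e^{-(h-\ep)n}.
\]
\end{enumerate}
\end{thm}

Part (a) is the equality that appears in the entropy criterion for the Poisson boundary \cite{KV}.

\subsection{An overview of the proof}

The difficulty in Theorem \ref{thm:dual} is that two distinct maps $\vp_u$ and $\vp_{u'}$ of length $n$ may be arbitrarily close in terms of $n$, and that their difference may have arbitrarily many zeros. We deal with this in two stages.

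First, we show that a common random prefix of length $m$ separates the dual cylinders of $u$ and $u'$, provided that the two maps are at distance at least $\exp(-e^{am})$. Otherwise $\vp_{u'}\circ\vp_u^{-1}$ essentially extends to a huge domain. By \ref{M2}, the rate of growth of its displacement must then increase exponentially from scale to scale, and there is no room for this.

Second, we show that inserting common random words between the blocks of two long words prevents repeated cancellations. The long words are then separated at a doubly exponential scale, however close the blocks are. The reason is that, if $\Phi$ has extremely close maps, then there is no $\Phi$-invariant mean on the set of nonzero holomorphic vector fields. An entropy computation along a tower of scales combines the two stages.

Given Theorem \ref{thm:dual}, the dimension formula follows from the entropy increase results of \cite{Ra,FR}.

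For absolute continuity, we show that the transfer operator destroys oscillations at each frequency. When $h>d\chi$, Theorem \ref{thm:dual} groups most words into large packets of close but separated maps. The separation inside a packet need not occur at the scale we want to smooth. We therefore pass to a high power of a self-adjoint averaging operator, a device familiar from spectral gap arguments such as \cite{BG}. By \ref{M2}, different packets point in linearly independent directions, so this power has very large entropy. That produces displacements of the required size on suitable cylinders. An oscillatory estimate in the spirit of Dolgopyat \cite{Do} finishes the proof. This estimate is elementary here, because we already know that $\dim\mu=d$.

\medskip
\noindent\textbf{Structure of the paper.} Section \ref{sec:pre} contains notation and basic facts. The two stages described above occupy Sections \ref{sec:cyl} and \ref{sec:spacers}, and Theorem \ref{thm:dual} is proved in Section \ref{sec:dual}. The two assertions of Theorem \ref{thm:main} are proved in Sections \ref{sec:dim} and \ref{sec:ac}, and the corollaries in Section \ref{sec:cor}.

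\section{Preliminaries}\label{sec:pre}

\subsection{Basic notation}

We write $D(x,r)$ for an open disc, $\|f\|_U$ for the supremum norm on $U$, and $\|f\|=\|f\|_\Omega$. The letters $C$ and $c$ stand for large and small positive constants, which may change from line to line. They depend on $\Phi$, on $p$ and, unless we say otherwise, on parameters fixed earlier. The relation $\ep_2\ll\ep_1$ means that $\ep_2$ is chosen small in terms of $\ep_1$. Holomorphic vector fields are identified with functions, so that $\vp^*V=(V\circ\vp)/\vp'$.

We use the following observation several times. Suppose that a random word is read from one end in blocks of $q$ letters, and that at each of $J$ steps the letters read so far single out one \emph{marked} block. Then, with probability at least $1-e^{-cJ}$, the marked block is the one that occurs in at least $cJ$ of the steps, where $c=c(q)>0$.

\subsection{The setup}

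We assume \ref{M1} and \ref{M2} throughout, and \ref{M3} from Section \ref{sec:dim} on. Fix thin neighbourhoods $\Omega\Subset\Omega_1\Subset\Omega_2$ on which $\Phi$ is still a holomorphic IFS, and $\theta<1$ with $|\vp_i'|\le\theta$ on $\Omega_2$. Fix $z_0\in K$, and $\rho_0<1/2$ with $D(x,2\rho_0)\subset\Omega$ for all $x\in K$. Put $r_u=|\vp_u'(z_0)|$, so that $e^{-C|u|}\le r_u\le\theta^{|u|}$.

The maps $\vp_u/r_u$ are uniformly bi-Lipschitz on $\Omega_2$; see \cite[Lemmas 2.2 and 2.3]{FR}. For a random $u\in\Lambda^n$ and fixed $\ep>0$, the event $|\log r_u+\chi n|>\ep n$ has probability $O(e^{-cn})$.

Let $E$ be holomorphic on $\Omega_1$ with $|E|\le1$. For $x\in K$, $\rho\le\rho_0$ and every word $u$, the three circles theorem gives
\begin{equation}\label{eq:holder}
\|E\|\le\|E\|_{D(x,\rho)}^{c/\log(1/\rho)},\qquad\|E\|\le\|E\circ\vp_u\|^{c/(|u|+1)}.
\end{equation}
Likewise $\|E\|\le\|E\|_U^{c(U)}$ for every disc $U\subset\Omega$, and $\|E\|_{\Omega_1}\le\|E\|^c$ if $|E|\le1$ on $\Omega_2$. We refer to all these inequalities as \eqref{eq:holder}.

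\begin{lem}\label{lem:reg}
Let $E$ be holomorphic on $\Omega_1$, with $|E|\le1$ and $\|E\|\ge e^{-T}$, where $T\ge1$. For all $v\in\Lambda^m$ outside a set of probability $CTe^{-cm}$,
\[
\Big\|\frac{E\circ\vp_v}{E(\vp_vz_0)}-1\Big\|_{\Omega_2}\le e^{-cm}.
\]
\end{lem}

\begin{proof}
We may assume that $m$ is large and $T\le e^{cm}$. By \ref{M1}, there are two words of equal length whose images of $\Omega$ are at positive distance. Hence, after any prefix $v_1$ with $r_{v_1}\ge Cs$, one of these two words forces $\vp_vz_0$ to avoid a given disc of radius $s$. So $\vp_vz_0$ lies in a given disc of radius $\theta^{m/2}$ with probability $O(e^{-cm})$.

Cover $K$ by finitely many discs $D(x,\rho_0/4)$ with $x\in K$. By \eqref{eq:holder} and the Poisson--Jensen formula, the set $Z$ of zeros of $E$ in $D(x,\rho_0)$ has $O(T)$ elements, and $|E'/E|\le CT(1+1/\dist(\cdot,Z))$ on $D(x,\rho_0/2)$. If $\vp_vz_0$ is at distance at least $\theta^{m/2}$ from all these zeros, then $\log E$ varies by $O(T\theta^{m/2})$ on $\vp_v(\Omega_2)$.
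\end{proof}

\subsection{The dual system}

For a left-infinite word $\omega$, let $\psi_\omega$ be the limit of $(\vp_u-\vp_u(z_0))/\vp_u'(z_0)$ along the suffixes $u$ of $\omega$. The maps $\psi_\omega$ are uniformly bi-Lipschitz, and $\NL\psi_\omega=\Xi_\omega$. The map $\psi_{\omega u}$ is an affine function of $\psi_\omega\circ\vp_u$, and so
\[
\Xi_{\omega u}=\Theta_u\Xi_\omega,\qquad\text{where}\quad\Theta_u\xi:=(\xi\circ\vp_u)\vp_u'+\NL\vp_u.
\]
Each $\Theta_u$ is injective on holomorphic functions on $\Omega$, and contracts $\|\cdot\|$ by the factor $\theta^{|u|}$. Let $\X$ be the compact set of all the $\Xi_\omega$, with this norm. We also use the vector fields $\partial_\omega=1/\psi_\omega'$ and $\partial_u=\vp_u'(z_0)/\vp_u'$.

\begin{lem}\label{lem:rigid}
\begin{enumerate}[label={\rm(\alph*)}]
\item The maps $\psi_\omega$ are not all M\"obius functions of one another.
\item For each $x\in K$, the function $\omega\mapsto\Xi_\omega(x)$ is nonconstant.
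\item The fields $\partial_\omega$ span an infinite-dimensional space.
\end{enumerate}
\end{lem}

\begin{proof}
If (a) failed, then each $\psi_\omega\circ\vp_i\circ\psi_\omega^{-1}$ would be M\"obius, contrary to \ref{M2}.

If $\Xi_\omega(x)$ is independent of $\omega$, then so is $\Xi_\omega(\vp_ux)$ for every $u$. The points $\vp_ux$ are dense in the infinite set $K$. Hence all the $\Xi_\omega$ coincide, contrary to (a).

Suppose that the span in (c) is finite-dimensional. It is invariant under each $\vp_u^*$. If $\omega=\dots uuu$, then $\vp_u$ is an affine contraction in the coordinate $\psi_\omega$. The monomial fields centred at its fixed point are eigenvectors with distinct eigenvalues, so the span consists of polynomial fields in this coordinate. Thus any two such coordinates $z$ and $y$ satisfy $dz/dy=P(z)$ and $dy/dz=Q(y)$, with polynomials $P$ and $Q$. If $P$ is constant, then $y$ is affine in $z$. Otherwise the relation $P(z)Q(y)=1$ shows that $y$ is algebraic in $z$. Being a primitive of a rational function, it is then rational in $z$. By symmetry $z$ is rational in $y$, so $y$ is a M\"obius function of $z$. Since periodic words are dense, this contradicts (a).
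\end{proof}

Write $\jet^k_xV\in\C^{k+1}$ for the $k$-jet of $V$ at $x$. Say that $k$ is \emph{admissible for} $\ell$ if, for every $x\in K$, the vectors $\jet_x^k\partial_\omega$ span a space of dimension at least $\ell$. By Lemma \ref{lem:rigid} and the compactness of $K$, every $\ell$ has an admissible $k$, and $k=1$ is admissible for $\ell=2$.

\begin{lem}\label{lem:jets}
Let $k$ be admissible for $\ell$. For $x\in K$, $s>0$, a subspace $W\subset\C^{k+1}$ with $\dim W<\ell$, and a random $u\in\Lambda^n$,
\[
\PP\{\dist(\jet_x^k\partial_u,W)\le s\}\le C\max\{s,e^{-n}\}^c.
\]
In particular, $\PP\{|\NL\vp_u(x)-y|\le s\}\le C\max\{s,e^{-n}\}^c$ for all $y\in\C$.
\end{lem}

\begin{proof}
By compactness there are $q$ and $s_0>0$ such that, for each pair $(x,W)$, some $w\in\Lambda^q$ satisfies $\dist(\jet^k_x\partial_u,W)>s_0$ for all $u$ ending with $w$. If $u=u_1v$, then $\partial_u$ is a multiple of $\vp_v^*\partial_{u_1}$. So the event in the lemma implies
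\[
\dist(\jet^k_{\vp_vx}\partial_{u_1},W_v)\le se^{C(|v|+1)},
\]
where $W_v$ depends only on $v$, $x$ and $W$, and $\dim W_v=\dim W$. Reading $u$ from the right, we therefore find an excluded block at each step, as long as $se^{C(|v|+1)}\le s_0$. For the last assertion, note that $\jet^1_x\partial_u=\partial_u(x)\,(1,-\NL\vp_u(x))$.
\end{proof}

\subsection{Information and large deviations}

Let $\Pi:\Lambda^{\mathbb N}\to K$ be the coding map. By \cite[Theorem 2.8]{FH},
\begin{equation}\label{eq:FH}
I(\omega_1;\Pi\omega)=\chi\dim\mu.
\end{equation}
On infinite words of either kind, $\sigma$ denotes the shift that deletes $\omega_1$. The next lemma will be applied to $\Pi$ and, with words read from the right, to $\Xi$.

\begin{lem}\label{lem:kraft}
Let $Z$ be a continuous map from $\Lambda^{\mathbb N}$ to a compact metric space, let $\kappa=I(\omega_1;Z(\omega))$, and let $\ep>0$. There are $\eta>0$ and sets $\mathcal U_n\subset\Lambda^n$ of probability $1-O(e^{-cn})$ such that the following holds for large $n$. Let $\mathcal W\subset\mathcal U_n$, and suppose that $\dist(Z(\sigma^j\omega),Z(\sigma^j\omega'))\le\eta$ whenever $j\le(1-\eta)n$ and $\omega,\omega'$ begin with words of $\mathcal W$ that share their first $j$ letters. Then $\PP(\mathcal W)\le e^{-(\kappa-\ep)n}$.
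\end{lem}

\begin{proof}
Approximate the conditional law of $\omega_1$ given $Z$ by a continuous function $q$ with values in the positive probability vectors. We can do so in such a way that $f(\omega)=\log(q_{\omega_1}(Z(\omega))/p_{\omega_1})$ has mean greater than $\kappa-\ep/4$. Let $\mathcal U_n$ consist of the words having a continuation $\omega$ with $\sum_{j<n}f(\sigma^j\omega)\ge(\kappa-\ep/2)n$. Since $f$ is continuous, the complement of $\mathcal U_n$ has exponentially small probability.

Put $n'=\lfloor(1-\eta)n\rfloor$. For each prefix of length $j<n'$ of a word of $\mathcal W$, choose one $\omega$ that begins with a word of $\mathcal W$ having this prefix, and declare $q(Z(\sigma^j\omega))$ to be the law of the next letter. After other prefixes use $p$. This defines a probability measure on $\Lambda^{n'}$. For small $\eta$, uniform continuity of $\log q$ shows that it gives each prefix $u\in\Lambda^{n'}$ of a word of $\mathcal W$ mass at least $e^{(\kappa-\ep)n}p_u$. Summing over these prefixes proves the lemma.
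\end{proof}

\section{Separation of dual cylinders}\label{sec:cyl}

This section is devoted to the following statement.

\begin{prop}\label{prop:cyl}
There is $a>0$ such that the following holds for all large $m$, with $t=e^{am}$. If $u,\tilde u$ are words of length at most $t$ and $\|\vp_u-\vp_{\tilde u}\|\ge e^{-t}$, then
\[
\PP\big\{v\in\Lambda^m:\ \dist(\Theta_{vu}\X,\Theta_{v\tilde u}\X)\le e^{-t^3}\big\}\le e^{-am}.
\]
\end{prop}

\subsection{A growth lemma}

For a holomorphic function $F\not\equiv0$ on a disc about $0$, put $M_F(r)=\max_{|y|=r}|F(y)|$. Let $n_F(r)$ be the right derivative of $\log M_F(r)$ with respect to $\log r$. It is nonnegative and nondecreasing. The next lemma says that a map close to the identity cannot have a nearly monomial displacement in all the coordinates $\psi_\omega$ at once.

\begin{lem}\label{lem:growth}
There is $0<\ep<1$ such that the following holds for all large $q$ and all $x\in K$. For each $w\in\Lambda^q$, let $u_w$ be a word ending with $w$, and let $F_w\not\equiv0$ be holomorphic on $D(0,2/\ep)$ with $|F_w|\le\ep$. On $D(x,\rho_0)$ put
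\[
g_w=\frac{\vp_{u_w}-\vp_{u_w}(x)}{\vp_{u_w}'(x)},\qquad V_w=g_w^{-1}\circ(\id+F_w)\circ g_w-\id.
\]
Suppose that $|V_w-V_{w'}|\le\ep M_{F_w}(\ep)$ on $D(x,\rho_0/2)$ for all $w,w'$. Then for some $w$,
\begin{equation}\label{eq:growth}
1+n_{F_w}(1/\ep)>(1+\ep)(1+n_{F_w}(\ep)).
\end{equation}
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\ep\to0$, $q\to\infty$ and $x\to x_*$. We pass to subsequences freely. Consider two equivalence relations on left-infinite words: having the same value $\Xi_\omega(x_*)$, and having M\"obius-related maps $\psi_\omega$. By Lemma \ref{lem:rigid} each has at least two classes, so some two words are inequivalent for both. Let $\psi_1,\psi_2$ be the corresponding maps, renormalized so that $\psi_i(x_*)=0$ and $\psi_i'(x_*)=1$. Let $g_i,F_i,V_i$ be the objects attached to their suffixes of length $q$. Then $g_i\to\psi_i$ and
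\[
V_i=(1+o(1))\,(F_i\circ g_i)/g_i'.
\]
Put $a_i=\log M_{F_i}(1)$ and $n_i=n_{F_i}(1)$. Since \eqref{eq:growth} fails,
\begin{equation}\label{eq:linear}
\log M_{F_i}(r)=a_i+\big(n_i+O(\ep(1+n_i))\big)\log r\qquad\text{for }\ep\le r\le1/\ep.
\end{equation}

Suppose first that one of the $n_i$, say $n_1$, is bounded. Then $e^{-a_1}F_1$ converges to an entire function with maximum modulus $r^N$, which must be a monomial $\alpha y^N$. Both $e^{-a_1}V_1$ and $e^{-a_1}V_2$ therefore converge near $x_*$ to $\alpha\psi_1^N/\psi_1'$. So $e^{-a_1}F_2$ has a nonzero limit near $0$. By \eqref{eq:linear}, $n_2$ and $a_2-a_1$ are bounded, and this limit is also a monomial. Comparing leading terms at $x_*$ gives $\psi_1^N/\psi_1'=\psi_2^N/\psi_2'$. If $N=2$, then $1/\psi_1-1/\psi_2$ is constant. If $N\ne2$, then $\NL\psi_1(x_*)=\NL\psi_2(x_*)$, because
\[
\psi_i^N/\psi_i'=(z-x_*)^N\big(1+(N/2-1)\NL\psi_i(x_*)(z-x_*)+\cdots\big).
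\]
Both conclusions contradict the choice of $\psi_1$ and $\psi_2$.

Suppose now that $n_1,n_2\to\infty$. The subharmonic functions $(\log|F_i|-a_i)/n_i$ are locally bounded above and have maximum $0$ on the unit circle. Hence they converge in $L^1_{\rm loc}$ to a subharmonic function. By \eqref{eq:linear} the limit is at most $\log|y|$, and by Hartogs' lemma it vanishes somewhere on the unit circle. By the maximum principle it equals $\log|y|$. Using Hartogs' lemma again, we get
\[
(\log\|V_i\|_U-a_i)/n_i\longrightarrow\log\|\psi_i\|_U
\]
for every closed disc $U\subset D(x_*,\rho_0/3)\setminus\{x_*\}$. Since $(\log M_{F_1}(\ep)-a_1)/n_1\to-\infty$, the hypothesis gives $\|V_1\|_U/\|V_2\|_U\to1$. Thus, near $x_*$, the inequality $|\psi_1(z)|<|\psi_1(z')|$ implies $|\psi_2(z)|\le|\psi_2(z')|$. So $\psi_2\circ\psi_1^{-1}$ has constant modulus on small circles about $0$. Being tangent to the identity, it is the identity, which is again a contradiction.
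\end{proof}

\subsection{Proof of Proposition \ref{prop:cyl}}

In this proof the constants $C,c$ do not depend on $a$, and we may assume that $m\le t$. Call $v$ \emph{bad} if it belongs to the event in the proposition. For each bad $v$ fix $\omega,\tilde\omega$ with
\begin{equation}\label{eq:bad}
\|\Xi_{\omega vu}-\Xi_{\tilde\omega v\tilde u}\|\le e^{-t^3}.
\end{equation}
For $j\le m$ write $v=v^jv_j$ with $|v_j|=j$. Put $G_j=\vp_{v_ju}$, $\tilde G_j=\vp_{v_j\tilde u}$, $x_j=G_j(z_0)$ and $\tilde x_j=\tilde G_j(z_0)$. Then $|x_j-\tilde x_j|=O(\theta^j)$, and $|G_j'|,|\tilde G_j'|\ge e^{-Ct}$.

\emph{Step 1: matching the derivatives.} Take $j=\lceil m/2\rceil$, $b=G_j'(z_0)$ and $\tilde b=\tilde G_j'(z_0)$. Both $\Xi_{\omega v^j}(x_j)$ and $\Xi_{\tilde\omega v^j}(\tilde x_j)$ equal $\NL\vp_{v^j}(x_j)+O(\theta^{m/2})$. Evaluating \eqref{eq:bad} at $z_0$ therefore gives
\[
(b-\tilde b)\,\NL\vp_{v^j}(x_j)=\NL\tilde G_j(z_0)-\NL G_j(z_0)+O\big(\theta^{m/2}\max\{|b|,|\tilde b|\}\big).
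\]
If $|b-\tilde b|\ge\theta^{m/4}\max\{|b|,|\tilde b|\}$, this confines $\NL\vp_{v^j}(x_j)$ to a disc of radius $O(\theta^{m/4})$ determined by $v_j$. By Lemma \ref{lem:jets}, such bad words have probability $O(e^{-cm})$. We discard them. The remaining bad words satisfy $\tilde G_m'(z_0)/G_m'(z_0)=1+O(\theta^{m/4})$.

\emph{Step 2: extension to a disc of fixed size.} Let $A$ be the affine map for which $A\circ\psi_\omega\circ G_m$ and $\psi_{\tilde\omega}\circ\tilde G_m$ have the same $1$-jet at $z_0$. Its derivative is bounded. So $\gamma=\psi_{\tilde\omega}^{-1}\circ A\circ\psi_\omega$ is holomorphic and bounded on $D(x_m,\rho_1)$ for a constant $\rho_1>0$. Integrating \eqref{eq:bad} gives
\begin{equation}\label{eq:gamma}
\gamma\circ G_m=\tilde G_m+O(e^{-t^3})\quad\text{on }D(z_0,\rho_0).
\end{equation}
Put $F(y)=\gamma(x_m+y)-x_m-y$. Then $F(0)=\tilde x_m-x_m$ and $F'(0)=O(\theta^{m/4})$. By \eqref{eq:holder} we have $\|\tilde G_m-G_m\|_{D(z_0,\rho_0)}\ge e^{-Ct}$. Hence
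\begin{equation}\label{eq:degree}
M_F(r)\ge e^{-Ct}\ \text{ for }Cr_v\le r<\rho_1,\qquad n_F(\rho_1/3)\le Ct.
\end{equation}

\emph{Step 3: growth.} Take $\ep$ and $q$ as in Lemma \ref{lem:growth}, with $\theta^q<\ep^2$. Let $j\in[m/2,3m/4]$ be a multiple of $q$. Put $\lambda_j=\vp_{v^j}'(x_j)$ and $F_j(y)=F(\lambda_jy)/\lambda_j$. By Taylor's formula, $|F_j|=O(\theta^{m/4})$ on $D(0,2/\ep)$. By \eqref{eq:degree}, $M_{F_j}(\ep)\ge e^{-Ct}$. The function that Lemma \ref{lem:growth} attaches to $x_j$, $v^j$ and $F_j$ is
\[
V=\vp_{v^j}^{-1}\circ\gamma\circ\vp_{v^j}-\id.
\]
By \eqref{eq:gamma}, $V\circ G_j=\tilde G_j-G_j+O(e^{-t^3/2})$ on $D(z_0,\rho_0)$. So the functions $V$ of two bad words with the same suffix $v_j$ differ by $O(e^{-t^3/2})$ on $D(x_j,e^{-Ct})$. By the three circles theorem they differ by at most $e^{-ct^2}$ on $D(x_j,\rho_0/2)$, which is smaller than $\ep M_{F_j}(\ep)$.

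It follows that each $v_j$ determines a marked block $w\in\Lambda^q$ such that every bad word ending with $wv_j$ satisfies
\[
1+n_F(|\lambda_j|/\ep)>(1+\ep)(1+n_F(\ep|\lambda_j|)).
\]
Indeed, otherwise we could choose a counterexample for each $w$ and contradict Lemma \ref{lem:growth}. The intervals $[\ep|\lambda_j|,|\lambda_j|/\ep]$ are disjoint. So by \eqref{eq:degree} a bad word uses the marked block at most $C\log t=Cam$ times, out of at least $m/(5q)$ steps. For small $a$ this has probability at most $e^{-cm}$. Decreasing $a$ if necessary completes the proof.\qed

\section{Random spacers}\label{sec:spacers}

Throughout this section we assume that
\begin{equation}\label{eq:ND}
\text{for infinitely many $n$ there are $u,\tilde u\in\Lambda^n$ with }0<\|\vp_u-\vp_{\tilde u}\|\le e^{-n^2}.
\end{equation}
Our goal is the following estimate.

\begin{prop}\label{prop:spacers}
There is $b>0$ such that the following holds for all large $m$. Let $n\le m$, $k\ge1$ and $T\ge km$. For $1\le j\le k$, let $u_j,\tilde u_j\in\Lambda^n$ satisfy either $u_j=\tilde u_j$ or
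\[
e^{-T}\le\|\vp_{u_j}-\vp_{\tilde u_j}\|\le\exp(-(km)^{3/2}).
\]
Let $r$ be the number of $j$ with $u_j\ne\tilde u_j$. Then, for independent random words $v_1,\dots,v_k\in\Lambda^m$,
\[
\PP\big\{\|\vp_{u_1v_1\dots u_kv_k}-\vp_{\tilde u_1v_1\dots\tilde u_kv_k}\|\le\exp(-Tm^{2k+2})\big\}\le2\exp(-bmr+ke^{-bm}).
\]
\end{prop}

\subsection{Moving pairs of discs}

Let $\Gamma$ be the set of finite compositions of the maps $\vp_i:\Omega\to\vp_i(\Omega)$ and their inverses, each on its natural domain. Fix a letter, denoted by $1$. In this subsection and the next we work in an affine renormalization of the coordinate $\psi_{\dots111}$ in which $\vp_1(z)=\lambda z$. The proof of the next lemma uses vector fields in the closure of a pseudogroup, a technique going back to Nakai \cite{Na}; see also \cite{Re}.

\begin{lem}\label{lem:discs}
There is an open half-disc $\mathcal H$ with the following property. Let $(U,U')$ and $(B,B')$ be two pairs of disjoint closed discs in $\mathcal H$. Then some $f\in\Gamma$, defined on $U\cup U'$, satisfies $f(U)\subset B$ and $f(U')\supset B'$. Moreover, $|f'|$ is within a factor $2$ of $\rad B/\rad U$ on $U$, and of $\rad B'/\rad U'$ on $U'$.
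\end{lem}

\begin{proof}
Let $D$ be a small disc about $0$. Let $\mathfrak g$ be the set of holomorphic vector fields on $D$ whose local flow maps are, on compact sets, uniform limits of elements of $\Gamma$. By Euler's approximation, $X\in\mathfrak g$ whenever $(f_l-\id)/s_l\to X$ locally uniformly, with $f_l\in\Gamma$ and $s_l\downarrow0$. By the product formulas for the flows of sums and brackets, $\mathfrak g$ is a real Lie algebra. It is closed under locally uniform limits and invariant under $\vp_1^*$.

We claim that $\mathfrak g$ contains a nonzero complex multiple of each $\partial_\omega$. Take $u,\tilde u$ as in \eqref{eq:ND}, and put $E=\vp_{\tilde u}-\vp_u$ and $\|E\|=e^{-T}$. Lemma \ref{lem:reg} gives a word $v$ of length $O(\log T)$ for which $E\circ\vp_v$ is a nonzero constant times $1+o(1)$. Let $w$ be the suffix of $\omega$ of length $\lfloor\log T\rfloor$. Since $|uvw|=O(\sqrt T)$, the map $f=\vp_{uvw}^{-1}\circ\vp_{\tilde uvw}$ tends to the identity as $n\to\infty$, and
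\[
f-\id=(1+o(1))\,(E\circ\vp_{vw})/\vp_{uvw}'.
\]
The right-hand side is a constant times $(1+o(1))\partial_\omega$, which proves the claim.

Let $X\in\mathfrak g$ have lowest Taylor term $a_jz^j$. Then $|\lambda|^{-n(j-1)}(\vp_1^n)^*X\to a_jz^j$ along any sequence $n\to\infty$ with $(\lambda/|\lambda|)^n\to1$. So $a_jz^j\in\mathfrak g$, and by induction every Taylor term of $X$ lies in $\mathfrak g$. By Lemma \ref{lem:rigid}(c), $\mathfrak g$ contains fields $a_jz^j$ with $|a_j|=1$ for infinitely many $j$. It also contains a nonzero constant field, which we may take to be $1$ after rotating the coordinate. Taking brackets with this field, and letting $a$ be a limit point of the $a_j$, we obtain $a\,\R[z]\subset\mathfrak g$.

Let $\mathcal H$ be the upper half of $D$. A function holomorphic near two disjoint closed discs in $\mathcal H$ is a uniform limit on them of real polynomials: apply Runge's theorem to the discs together with their mirror images, and symmetrize. Hence it is also a uniform limit of elements of $\mathfrak g$.

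Now move $(U,U')$ to a slightly shrunk $B$ and a slightly enlarged $B'$, along a smooth path of pairs of disjoint discs in $\mathcal H$. The velocity of this motion is an affine vector field near each disc. Divide time into short intervals. On each interval, approximate the velocity on slightly larger discs by an element of $\mathfrak g$, and approximate the flow of that element by an element of $\Gamma$. The composition of these elements has the required properties.
\end{proof}

\subsection{Tests on vector fields}

A \emph{weight} $\sa$ is a positive continuous function on a compact subset $U\subset\Omega$ with nonempty interior. For a holomorphic vector field $V\not\equiv0$ on $\Omega$, put $|V|_\sa=\max_U\sa|V|$. A \emph{test} is a function of the form
\[
f(V)=\tau\big(|V|_{\sa_1}/|V|_{\sfb_1},\dots,|V|_{\sa_l}/|V|_{\sfb_l}\big),
\]
where $\tau:[0,\infty]^l\to\R$ is continuous. We have $|\vp^*V|_\sa=|V|_{\vp\sa}$, where $\vp\sa=(\sa/|\vp'|)\circ\vp^{-1}$. So the algebra of tests is independent of the coordinate, and is preserved by composition with each $\vp_i^*$.

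\begin{lem}\label{lem:tests}
There are tests $f_i$, $i\in\Lambda$, such that
\[
\sum_ip_i\big(f_i(\vp_i^*V)-f_i(V)\big)\ge1\qquad\text{for all }V\not\equiv0.
\]
\end{lem}

\begin{proof}
Otherwise no function in the linear space of such sums has positive infimum. By the Hahn--Banach theorem there is then a positive normalized functional on tests that is invariant under every $\vp_i^*$. It is given by a probability measure on the closure of the image of $V\mapsto(|V|_\sa/|V|_\sfb)_{\sa,\sfb}$ in a product of copies of $[0,\infty]$. Let $X(\sa,\sfb)$ be the coordinate random variables. If $f\in\Gamma$ is defined on the domains of $\sa$ and $\sfb$, then $X(f\sa,f\sfb)$ and $X(\sa,\sfb)$ have the same law.

Identify a closed disc $U$ with the constant weight $1/\rad U$ on it. By Lemma \ref{lem:discs}, for any two pairs of disjoint discs in $\mathcal H$,
\begin{equation}\label{eq:dom}
X(U,U')\text{ is stochastically dominated by }4X(B,B').
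\end{equation}
So the event $\{X(U,U')=\infty\}$ has the same probability for all pairs. This event is monotone in each disc, and hence changes only by a null set when one disc is enlarged. Choose three discs $U_1,U_2,U_3$ such that any two lie in a disc in $\mathcal H$ that is disjoint from the third. The events attached to the pairs
\[
(U_1,U_2),\quad(U_3,U_2),\quad(U_3,U_1),\quad(U_2,U_1)
\]
then agree almost surely. The first and last are disjoint. So every $X(U,U')$ is almost surely finite.

Fix discs $U,U'$ such that the concentric double $2U$ lies in $\mathcal H$ and is disjoint from $U'$. Take $M$ so large that the event $\{X(2U,U')<M,\ X(U',U)<M\}$ has probability at least $0.9$. By \eqref{eq:dom} we may also assume that $\PP\{X(B,U')<M\}\ge0.9$ for every disc $B\subset U$. Fix $N$ points in the interior of $U$, and consider the discs $B$ of small radius $s$ about them. With positive probability, the first event holds and $X(B,U')<M$ for at least half of these discs.

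These conditions are open, so they hold for an actual field $V$. Normalizing it, we get $\|V\|_U=1$ and $\|V\|_{2U}\le2M^2$, while $|V|=O(s)$ at half of the $N$ points. Let $s\to0$. Montel's theorem gives a function with the same bounds and at least $N/2$ zeros in $U$. For large $N$ this contradicts Jensen's formula.
\end{proof}

\subsection{Proof of Proposition \ref{prop:spacers}}

Here $o(1)$ refers to $m\to\infty$. Let $w$ and $\tilde w$ be the two concatenations, of length $L=k(n+m)$. Let $W_i,\tilde W_i$ be the maps of their prefixes of length $i$, and put
\[
E_i=\tilde W_i-W_i,\qquad V_i=E_i/W_i',\qquad\gamma_i=W_i^{-1}\circ\tilde W_i.
\]
By \eqref{eq:holder}, $\|E_i\|_{\Omega_1}\le\exp(-c(km)^{3/2})$, whereas $|W_i'|\ge e^{-CL}$. So $\gamma_i$ is defined on $\Omega_1$, and $\gamma_i-\id=(1+o(1))V_i$. If position $i$ lies in one of the spacers $v_j$ and carries the letter $w_i$, then $E_i=E_{i-1}\circ\vp_{w_i}$ and $V_i=\vp_{w_i}^*V_{i-1}$.

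Put $\tau_j=Tm^{2j+2}$, and let $J$ be the set of $0\le j\le k$ with $\|E_{j(n+m)}\|>e^{-\tau_j}$. On the event in the proposition, $0,k\notin J$. If $j-1,j\notin J$, then \eqref{eq:holder} gives
\[
e^{-CL}\|\vp_{u_j}-\vp_{\tilde u_j}\|\le e^{-\tau_{j-1}}+Ce^{-c\tau_j/m},
\]
which forces $u_j=\tilde u_j$. Hence $|J|\ge r/2$. Let $\mathcal E_J$ be the part of the event on which this set equals a given $J$. We shall show that
\begin{equation}\label{eq:pattern}
\PP(\mathcal E_J)\le2e^{-4bm|J|}.
\end{equation}
Summing over $J$ then gives the bound $2e^{-bmr}(1+e^{-2bm})^k$, which suffices.

Let $i$ be a position in a spacer $v_j$ with $j\in J$. We first check that, on $\mathcal E_J$, the letters after position $i$ nearly determine the values at $V_i$ of the tests of Lemma \ref{lem:tests}. On $\mathcal E_J$ we have $\|E_i\|>e^{-\tau_j}$. By \eqref{eq:holder}, $|V_i|_\sa\ge e^{-C\tau_j}$ for each of the finitely many weights occurring in these tests. Let $j'>j$ be the next index outside $J$. Let $G,\tilde G$ be the maps of the subwords of $w,\tilde w$ from position $i+1$ to position $j'(n+m)$. Then
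\[
\gamma_i\circ\tilde G=G+O(e^{-\tau_{j'}+CL})\quad\text{on }\Omega.
\]
So, for two outcomes in $\mathcal E_J$ that have the same letters after position $i$, inequality \eqref{eq:holder} shows that the maps $\gamma_i$ differ on $\Omega$ by at most
\[
\exp\Big(-\frac{c\tau_{j'}}{m(j'-j+1)}\Big)\le e^{-cm\tau_j}.
\]
Hence their norms $|V_i|_\sa$ agree up to a factor $1+o(1)$, and their test values agree up to $o(1)$.

For each choice of the letters after position $i$ that occurs in $\mathcal E_J$, select one such outcome, and call its field $\hat V_i$. Put $\bar f=\sum_lp_lf_l$, and form the following two sums over the $m|J|$ positions $i$ in the spacers indexed by $J$:
\[
S_1=\sum_i\big(f_{w_i}(V_i)-\bar f(V_{i-1})\big),\qquad S_2=\sum_i\big(f_{w_i}(\hat V_i)-\bar f(\hat V_i)\big).
\]
Undefined terms occur only off $\mathcal E_J$. We set them equal to $1$ in $S_1$ and to $0$ in $S_2$.

By Lemma \ref{lem:tests}, each term of $S_1$ has conditional mean at least $1$ given the earlier letters. Each term of $S_2$ has conditional mean $0$ given the later letters. On $\mathcal E_J$ the terms $\bar f(V_i)-\bar f(V_{i-1})$ telescope along each spacer, and so $S_1-S_2=o(m|J|)$. Thus on $\mathcal E_J$ either $S_1\le2m|J|/3$ or $S_2\ge m|J|/3$. Azuma's inequality, applied once in each direction, gives \eqref{eq:pattern}.\qed

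\section{The entropy of the dual measure}\label{sec:dual}

In this section we prove Theorem \ref{thm:dual}. Put $h^*=I(\omega_1;\Xi_\omega)$. Since the maps $\Theta_u$ are injective, the chain rule gives
\begin{equation}\label{eq:additive}
I(u;\Xi_{\omega u})=nh^*\qquad\text{for a random }u\in\Lambda^n.
\end{equation}
The left-hand side is at most $H(\vp_u)$, so $h^*\le h$.

For $u\in\Lambda^n$, let $[u]_T$ be the component of $u$ in the graph that joins two words when their maps are within $e^{-T}$ of each other. Let $H_n(T)$ be the entropy of $[u]_T$. These partitions refine as $T$ grows, and $H_n(T)=H(\vp_u)$ for large $T$. So Theorem \ref{thm:dual}(a) follows from the next two propositions.

\begin{prop}\label{prop:coarse}
$\limsup_nH_n(n^4)/n\le h^*$.
\end{prop}

\begin{prop}\label{prop:fine}
$H(\vp_u)-H_n(n^4)=o(n)$.
\end{prop}

\subsection{Information at finite precision}

Say that a random variable $Y$ \emph{locates} a random element $\xi\in\X$ \emph{within} $s$ if, almost surely, the conditional law of $\xi$ given $Y$ is supported on a set of diameter at most $s$. Let $\iota(T)$ be the infimum of $I(\omega_1;Y)$ over all $Y$ that locate $\Xi_\omega$ within $e^{-T}$.

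\begin{lem}\label{lem:iota}
\begin{enumerate}[label={\rm(\alph*)}]
\item The function $\iota$ is nondecreasing and tends to $h^*$.
\item If $(Y,\omega_j\dots\omega_1)$ locates $\Xi_{\sigma^j\omega}$ within $e^{-T_j}$ for each $0\le j<L$, then $I(\omega_L\dots\omega_1;Y)\ge\sum_j\iota(T_j)$. If $Y$ locates $\Xi_\omega$ within $e^{-T}$ and $T\ge CL$, then one can take $T_j=cT/L$.
\item For large $T$ there is a randomized function $Y$ of $\Xi_\omega$ that locates it within $e^{-T}$ and satisfies $I(\omega_L\dots\omega_1;Y)\le L(\iota(CT)+e^{-T})$ for all $L$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Clearly $\iota$ is nondecreasing and $\iota\le h^*$. Suppose that $Y$ locates $\Xi_\omega$ within $e^{-T}$, and sample $\hat\Xi$ independently from the conditional law of $\Xi_\omega$ given $Y$. Then $\|\hat\Xi-\Xi_\omega\|\le e^{-T}$ and $I(\omega_1;\hat\Xi)\le I(\omega_1;Y)$. Now use the lower semicontinuity of mutual information.

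(b) The first assertion is the chain rule. The second follows from \eqref{eq:holder}, since $\Theta_s\xi-\Theta_s\xi'=((\xi-\xi')\circ\vp_s)\vp_s'$.

(c) Cover $\X$ by $e^{CT}$ balls of radius $\rho=e^{-T}/4$. Let $Y$ be a centre $\xi$, chosen with probability proportional to $(2\rho-\|\Xi_\omega-\xi\|)_+$. The law of $Y$ is an $e^{C'T}$-Lipschitz function of $\Xi_\omega$ in total variation. Condition on a suffix $s$ of $\omega$ of length $j$. As in (a), take $\hat\Xi$ within $e^{-C''T}$ of $\Xi_{\sigma^j\omega}$, with $I(\omega_{j+1};\hat\Xi)$ at most $\iota(C''T)+e^{-2T}$. Apply the same random rule to $\Theta_s\hat\Xi$. For large $C''$, the result can be coupled to equal $Y$ outside probability $e^{-2T}$. Since $\omega_{j+1}$ takes finitely many values, $I(\omega_{j+1};Y\mid s)\le\iota(C''T)+e^{-T}$. Now sum over $j$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:coarse}}

Write $[u]=[u]_{n^4}$. Fix small $\delta,\ep>0$, and put $m=\lfloor\ep\delta n\rfloor$. The constants $C,c$ below do not depend on $\delta$ or $\ep$. Let $u\in\Lambda^n$, $v\in\Lambda^m$ and the left-infinite words $\omega,\eta$ be independent. Put $Y=\Xi_{\omega vu}$. Let $Z$ consist of
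\begin{itemize}
\item the function $\Xi_{\eta u}$;
\item the last $\lfloor\delta n\rfloor$ letters of $\eta$ and the first $\lfloor\delta n\rfloor$ letters of $u$;
\item the cell containing $\log\vp_u'(z_0)$ in a grid of mesh $e^{-\delta n}$.
\end{itemize}
By \eqref{eq:additive},
\begin{equation}\label{eq:c1}
H([u]\mid Z)\ge H_n(n^4)-nh^*-C\delta n.
\end{equation}

Let $(\eta',u')$ be sampled independently from the conditional law of $(\eta,u)$ given $Z$. Then $\psi_{\eta'}\circ\vp_{u'}=A\circ\psi_\eta\circ\vp_u$ for an affine map $A$. Comparing $1$-jets at $z_0$ shows that $A$ is $O(e^{-c\delta n})$-close to the identity. So is $\gamma=\psi_\eta^{-1}\circ A^{-1}\circ\psi_{\eta'}$ on $\Omega_1$, and $\vp_u=\gamma\circ\vp_{u'}$. Hence
\[
Y=\Theta_{u'}\xi,\qquad\text{where }\xi=\NL(\psi_{\omega v}\circ\gamma)\text{ and }\|\xi-\Xi_{\omega v}\|=O(e^{-c\delta n}).
\]
If $u'=u''s$, then $(Y,s)$ determines $\Theta_{u''}\xi$, and so locates $\Xi_{\omega vu''}$ within $e^{-c\delta n}$. In particular $(Y,u')$ locates $\Xi_{\omega v}$ within $e^{-c\delta n}$. Applying Lemma \ref{lem:iota}(b) to the random word $\omega vu'$, we get
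\[
I(Z,v;Y)\ge I(vu';Y)\ge n\,\iota(c\delta n)+m\,\iota(c/\ep).
\]
Since $I(u,v,Z;Y)=(n+m)h^*$, it follows that
\begin{equation}\label{eq:c2}
I(u;Y\mid Z,v)\le m(h^*-\iota(c/\ep))+o(n).
\end{equation}

The left-hand side is the relative entropy of the law of $(u,Y,Z,v)$ with respect to the law of $(u',Y,Z,v)$. Call a word \emph{light} if its class has conditional probability at most $e^{-am}$ given $Z$, where $a$ comes from Proposition \ref{prop:cyl}. Let $\pi$ be the probability that $u$ is light. Consider the event that the first coordinate $w$ is light and $Y\in\Theta_{vw}\X$. Under the first law it has probability $\pi$. Under the second it has probability at most $2e^{-am}$. Indeed, the case $[u']=[u]$ contributes at most $e^{-am}$ by lightness. So does the case $[u']\ne[u]$, by Proposition \ref{prop:cyl}, because $v$ is independent of $(u,u')$ and $e^{am}\ge n^4$. Thus
\[
I(u;Y\mid Z,v)\ge\pi am-2\log2.
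\]
We also have $H([u]\mid Z)\le am+\pi n\log|\Lambda|+1$. Together with \eqref{eq:c1} and \eqref{eq:c2}, these bounds give
\[
H_n(n^4)/n\le h^*+C\delta+C(h^*-\iota(c/\ep))+o(1).
\]
Let $n\to\infty$, and then $\delta,\ep\to0$.\qed

\subsection{Proof of Proposition \ref{prop:fine}}

We may assume \eqref{eq:ND}, since otherwise $H_n(n^4)=H(\vp_u)$ for large $n$. Let $n$ be large, and put $k_0=n$ and $k_{l+1}=2^{k_l}$. We claim that $\Delta_l=H_n(k_{l+1}^4)-H_n(k_l^4)$ satisfies
\begin{equation}\label{eq:tower}
\Delta_l\le Cn\big(\iota(k_{l+2})-\iota(k_l)+1/k_l\big)+4|\Lambda|^{-2n}.
\end{equation}
Since the partitions are nested, at most $|\Lambda|^n$ of the $\Delta_l$ are nonzero. Summing \eqref{eq:tower} over these gives $H(\vp_u)-H_n(n^4)\le Cn(h^*-\iota(n))+O(1)$, as required.

Fix $l$, and write $k=k_l$, $T=k_{l+1}^4$ and $\Delta=\Delta_l$. Take $b$ from Proposition \ref{prop:spacers}. Let $m$ be a constant multiple of $n$ with $m\ge n$ and $bm\ge6n\log|\Lambda|$. Let $M$ be a large constant multiple of $km$, so that $t=e^{aM}$ satisfies
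\[
t\ge Tm^{2k+2}\qquad\text{and}\qquad t\ge k|\Lambda|^{2k(n+m)}.
\]
Since $\log t=O(k^2)$, we have $Ct^3\le k_{l+2}$.

We generate independent random words $u_1,\dots,u_k\in\Lambda^n$ as follows. Let $(B_j,A_j)$ have the law of $([u]_{k^4},[u]_T)$. Independently, let $R_j$ assign to every class $[u]_T$ a representative, sampled from the conditional law on that class. Put $u_j=R_j(A_j)$. Let $v_0\in\Lambda^M$, $v_1,\dots,v_k\in\Lambda^m$ and $\omega$ be further independent random words. Put
\[
A=(A_j)_j,\qquad Z_0=(B_j,R_j)_j,\qquad Z=(Z_0,v_0,\dots,v_k),
\]
and let $w=v_0u_1v_1\dots u_kv_k$. This word has length $L=O(kn)$, and $H(A\mid Z)=H(A\mid Z_0)=k\Delta$. Let $Y$ be the variable of Lemma \ref{lem:iota}(c) that locates $\Xi_{\omega w}$ within $e^{-t^3}$. We estimate $I(A;Y\mid Z)$ from both sides.

\emph{Upper bound.} Resample $A$ given $Z$ to obtain a word $w^\sharp$. Then $\|\vp_w-\vp_{w^\sharp}\|\le Ck|\Lambda|^ne^{-k^4}$. Since $L=O(k^2)$, inequality \eqref{eq:holder} and Cauchy's estimates show that $Y$ locates $\Xi_{\omega w^\sharp}$ within $e^{-ck^4}$. By Lemma \ref{lem:iota}(b), $I(Z;Y)\ge I(w^\sharp;Y)\ge L\,\iota(k)$. Therefore
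\begin{equation}\label{eq:upper}
I(A;Y\mid Z)=I(w;Y)-I(Z;Y)\le L(\iota(k_{l+2})-\iota(k))+1.
\end{equation}

\emph{Lower bound.} Resample $(A,\omega)$ given $(Z,Y)$, obtaining $\tilde A$ and words $\tilde u_j=R_j(\tilde A_j)$. Let $r$ be the number of $j$ with $A_j\ne\tilde A_j$. The two resulting points of $\X$ are within $e^{-t^3}$ of each other. Apply Proposition \ref{prop:cyl} to $v_0$, with a union bound over all pairs of words of length $k(n+m)$. We find that the event
\[
\mathcal E=\big\{\|\vp_{u_1v_1\dots u_kv_k}-\vp_{\tilde u_1v_1\dots\tilde u_kv_k}\|\le e^{-t}\big\}
\]
has probability at least $1-1/k$.

The spacers $(v_1,\dots,v_k)$ are independent of $(Z_0,A)$. So their mutual information with $(Z_0,A,\tilde A)$ is at most $H(\tilde A\mid Z_0)=k\Delta$. Under the law that makes them independent of $(Z_0,A,\tilde A)$, Proposition \ref{prop:spacers} bounds the expectation of $\exp(bmr1_{\mathcal E})$ by $1+2\exp(ke^{-bm})$. The variational inequality for relative entropy now gives
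\[
bm\,\E(r1_{\mathcal E})\le k\Delta+ke^{-bm}+2.
\]
Also $\E r\le\E(r1_{\mathcal E})+1$. The binary entropy of $x$ is at most $\lambda x+e^{-\lambda}$ for every $\lambda>0$. Using this with $\lambda=2n\log|\Lambda|$ in Fano's inequality, we get
\begin{align*}
H(A\mid Z,Y)\le H(A\mid\tilde A)&\le3n\log|\Lambda|\cdot\E r+k|\Lambda|^{-2n}\\
&\le k\Delta/2+2k|\Lambda|^{-2n}+O(n).
\end{align*}
Thus $I(A;Y\mid Z)\ge k\Delta/2-2k|\Lambda|^{-2n}-O(n)$. Comparing this with \eqref{eq:upper} proves \eqref{eq:tower}.\qed

\subsection{Proof of Theorem \ref{thm:dual}(b)}

Apply Lemma \ref{lem:kraft} to $\Xi$, for which $\kappa=h$ by part (a). Let $\mathcal W$ be the set of $u\in\mathcal U_n$ with $\|\vp_u-g\|\le e^{-Bn}$. Suppose that $u_1s,u_2s\in\mathcal W$ and $|s|\le(1-\eta)n$. By Cauchy's estimates, $|\NL\vp_{u_1}-\NL\vp_{u_2}|\le e^{-(B-C)n}$ on $D(\vp_sz_0,e^{-Cn})$. By \eqref{eq:holder}, for all $\omega,\omega'$,
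\[
\|\Xi_{\omega u_1}-\Xi_{\omega'u_2}\|\le Ce^{-c(B-C)}+O(\theta^{\eta n}).
\]
This is at most $\eta$ for large $B$ and $n$, so the lemma gives the required bound.\qed

\section{The dimension formula}\label{sec:dim}

We now prove the first assertion of Theorem \ref{thm:main}, using Rapaport's reduction to polynomials \cite{Ra}. Write $H(X;s)$ for the entropy of a random vector or polynomial $X$ with respect to a grid of mesh $s$. Put $\alpha=\dim\mu$. Let $\mathbb B$ be $[0,1]$ if $d=1$ and the unit disc if $d=2$. The following statement is \cite[Theorem 3.1]{Ra} for $d=1$ and \cite[Theorem 5.1]{FR} for $d=2$. Neither result assumes exponential separation, and their standing assumptions follow from \ref{M1}--\ref{M3}.

\begin{thm}\label{thm:inc}
Suppose that $\alpha<d$. For every $k\ge1$ and $\ep>0$ there is $\rho>0$ such that the following holds for large $N$. Let $q$ be a random polynomial over $\KK$ of degree at most $k$, with coefficients bounded by $1/\ep$, with $|q'|\ge\ep$ on $\mathbb B$, and with $H(q;e^{-N})\ge\ep N$. Let $\psi$ be a holomorphic injection on $\Omega_1$ with $\ep\le|\psi'|\le1/\ep$, mapping $[0,1]$ (if $d=1$) or $\Omega$ (if $d=2$) into $\mathbb B$. If $X'$ has law $\mu$ and is independent of $q$, then
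\[
H(q(\psi X');e^{-N})\ge(\alpha+\rho)N.
\]
\end{thm}

Let $u\in\Lambda^n$ be random, let $X'$ be independent with law $\mu$, and put $X=\vp_uX'$. By \eqref{eq:FH} and the chain rule, $n\alpha\chi=I(u;X)\le H(\vp_u)$. So $\alpha\le h/\chi$. Suppose for a contradiction that $\alpha<d$ and $\Delta:=h-\alpha\chi>0$.

Write $u=u'v$ with $|v|=\lfloor\delta n\rfloor$, where $\delta>0$ is small and $\delta\log|\Lambda|<\Delta/4$. Put $s=e^{\lfloor\log r_u\rfloor}$, and let $y$ be a point of the grid of mesh $s$ in $\KK$ nearest to $\vp_uz_0$. Put $Z=(v,s,y)$. We have $\E|\log s+\chi n|=o(n)$ and $|X-y|=O(s)$. Since $\mu$ is exact dimensional, for every fixed $B$,
\begin{equation}\label{eq:d1}
H(Z)\le(\alpha\chi+\Delta/4)n+o(n),\qquad H\Big(\frac{X-y}{s};e^{-Bn}\,\Big|\,Z\Big)\le\alpha Bn+o(n).
\end{equation}
Take $B$ larger than the constant of Theorem \ref{thm:dual}(b) for $\ep=\Delta/4$.

Put $\psi=\frac12+(\vp_v-\vp_vz_0)/(C_1r_v)$, where $C_1$ is a large constant. Let $q_u$ be the Taylor polynomial of degree $k$ at $\frac12$ of
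\[
z\mapsto s^{-1}\Big(\vp_{u'}\big(\vp_vz_0+C_1r_v(z-\tfrac12)\big)-y\Big).
\]
Its constant term is bounded, its linear coefficient is comparable to $1$, and its higher coefficients are $o(1)$. For a large fixed $k$,
\[
(\vp_u-y)/s=q_u\circ\psi+O(r_v^k)=q_u\circ\psi+O(e^{-Bn})\quad\text{on }\Omega.
\]
So $Z$ and the cell of $q_u$ of mesh $e^{-Bn}$ determine $\vp_u$ up to $O(e^{-Bn})$. By Theorem \ref{thm:dual}(b), their joint entropy is at least $(h-\Delta/4)n-o(n)$. Hence $H(q_u;e^{-Bn}\mid Z)\ge\Delta n/2-o(n)$.

For each value of $Z$ this conditional entropy is at most $n\log|\Lambda|$. It is therefore at least $\Delta n/4$ on a set of values whose probability is bounded below. For these values, Theorem \ref{thm:inc} shows that $(X-y)/s$ has entropy at least $(\alpha+\rho)Bn-O(1)$ at scale $e^{-Bn}$. For all other values this entropy is at least $\alpha Bn-o(n)$, as one sees by conditioning on $u$. This contradicts \eqref{eq:d1}.\qed

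\section{Absolute continuity}\label{sec:ac}

In this section we assume that $h>d\chi$, so that $\dim\mu=d$. For a function $f$ on $\KK$, write $\vp f$ for the density of the pushforward of $f\,dz$ under $\vp$. Put $Pf=\sum_ip_i\,\vp_if$. This operator does not increase $L^1$ norms.

A \emph{$\delta$-wave} is a function $f:\KK\to[-1,1]$ that is supported in $\Omega$, is $\delta^{-1}$-Lipschitz, and satisfies $|\int fg|\le\delta\|\nabla g\|_1$ for all $g\in C_c^\infty(\KK)$. The main step is the following estimate.

\begin{prop}\label{prop:wave}
For all small $\delta$, every $\delta$-wave $f$ and all $N\ge C\log(1/\delta)$, we have $\|P^Nf\|_1\le\delta^c$.
\end{prop}

\subsection{Consequences of full dimension}

\begin{lem}\label{lem:flat}
For every $\ep>0$ and all large $n$ there is a set $\mathcal G_n\subset\Lambda^n$ of probability $1-O(e^{-c(\ep)n})$ such that
\[
\sum_{w\in\mathcal G_n}p_wr_w^{-d}1_{\vp_w(\Omega)}\le e^{\ep n}.
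\]
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:kraft} to $\Pi$, for which $\kappa=d\chi$ by \eqref{eq:FH}. Fix $y$, and let $\mathcal W$ be the set of $w\in\mathcal U_n$ with $y\in\vp_w(\Omega)$. If $\omega$ begins with a word of $\mathcal W$ having a prefix $s$ of length $j$, then $\Pi\sigma^j\omega=\vp_s^{-1}y+O(\theta^{n-j})$. So the lemma gives $\PP(\mathcal W)\le e^{-(d\chi-\ep/2)n}$. It remains to discard the words with $r_w^{-d}>e^{(d\chi+\ep/2)n}$.
\end{proof}

\begin{lem}\label{lem:osc}
There is $C_0$ such that the following holds for small $\delta$. Let $f$ be a $\delta$-wave, $z\in\Omega\cap\KK$ and $0\ne b\in\KK$. Let $w_1$ be a word, and let $w_2$ be a random word of length at least $C_0\log(1/\delta)$. Then $\tau=b/\vp_{w_1w_2}'(z)$ satisfies
\[
|\E f(z+\tau)|\le\delta^{0.02}+\PP\{|\tau|\notin[\delta^{0.9},1]\}.
\]
\end{lem}

\begin{proof}
A character $\zeta$ of the multiplicative group $\KK^*$ has a frequency $\xi\in\KK$, defined by $\zeta(e^y)=e^{i\operatorname{Re}(\xi y)}$ for $y\in\KK$. We first show that
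\begin{equation}\label{eq:mellin}
|\E\zeta(\tau)|\le\delta^4\qquad\text{if }\delta^{-0.01}\le|\xi|\le\delta^{-3}.
\end{equation}
Let $L$ be minimal with $\theta^L\le\delta^{10}$, and let $u,v\in\Lambda^L$ be independent random words. Let $\alpha,\beta$ be functions of modulus one, and put
\[
S=\E\,\alpha(u)\beta(v)\zeta(\vp_u'(\vp_vz_0)),\qquad\Psi(x)=\E\,\alpha(u)\zeta(\vp_u'(x)).
\]
The function $\Psi$ varies by $O(\delta^7)$ on each set $\vp_v(\Omega)\cap\KK$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:flat}, for every $\ep>0$,
\[
|S|^2\le\E|\Psi(\vp_vz_0)|^2\le\delta^{c(\ep)}+\delta^{-\ep}\int_{\dist(x,K)\le\delta^5}|\Psi(x)|^2\,dx.
\]
Cover the domain of integration, with bounded overlap, by balls of radius $|\xi|^{-2/3}$ centred in $K$. On the ball centred at $x$,
\[
\zeta\Big(\frac{\vp_u'(x+y)}{\vp_{u'}'(x+y)}\Big)=\mathrm{const}\cdot\exp\Big(i\operatorname{Re}\big(\xi(\NL\vp_u(x)-\NL\vp_{u'}(x))y\big)\Big)+O(|\xi|^{-1/3}).
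\]
The mean of this over the ball is $O(|\xi|^{-1/6})$, unless $|\NL\vp_u(x)-\NL\vp_{u'}(x)|\le|\xi|^{-1/6}$. For independent $u,u'$ the exception has probability $O(\delta^c)$, by Lemma \ref{lem:jets}. So the integral is $O(\delta^c)$, with $c$ independent of $\ep$. Taking $\ep$ small gives $|S|\le\delta^c$.

Now cut the end of $w_2$ into blocks $o_0u_1v_1o_1\dots u_Jv_Jo_J$ of length $L$. Condition on all letters outside the blocks $u_i$ and $v_i$. In the chain rule for $\vp_{w_1w_2}'(z)$, each factor is evaluated at a point that is determined up to $O(\delta^{10})$ by the next block. So, up to an error $O(\delta^7)$, the expectation of $\zeta(\vp_{w_1w_2}'(z))$ is a constant of modulus one times a product of $J$ sums of the form $S$. A large constant $J$ gives \eqref{eq:mellin}.

Let $\nu$ be the law of $\tau$, and let $\eta_s$ be a smooth symmetric approximate identity of width $s$ on $\KK^*$. By Plancherel's theorem for the Haar measure,
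\[
\|\nu*\eta_{\delta^2}-\nu*\eta_{\delta^{0.05}}\|_2=O(\delta^{0.03}).
\]
Indeed, the two multipliers differ by $O(\delta^{0.04})$ for $|\xi|\le\delta^{-0.01}$, the middle range is covered by \eqref{eq:mellin}, and both multipliers decay rapidly for $|\xi|\ge\delta^{-3}$.

Let $G(y)$ be $f(z+y)$ times a smooth cutoff in $\log|y|$, which equals $1$ for $\delta^{0.9}\le|y|\le1$ and vanishes unless $\delta^{0.9}/2\le|y|\le2$. Then $\|G\|_2^2=O(\log(1/\delta))$ and $G*\eta_{\delta^2}=G+O(\delta)$. Each value of $G*\eta_{\delta^{0.05}}$ has the form $\int fg$ with $\|\nabla g\|_1=O(\delta^{-0.95})$, and so is $O(\delta^{0.05})$. Hence $|\int G\,d\nu|\le\delta^{0.02}$, which proves the lemma.
\end{proof}

\subsection{Packets}

\begin{lem}\label{lem:packets}
There are $0<\kappa<1$ and $B>0$ such that the following holds for large $n$, with $M=\lceil e^{\kappa n}\rceil$. There is a coupling of words $u_1,\dots,u_M$, each of law $p^n$, such that with probability $1-O(e^{-\kappa n})$ the maps $\gamma_j=\vp_{u_1}^{-1}\circ\vp_{u_j}$ are defined on $\Omega_1$ and satisfy there
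\[
|\gamma_j-\id|\le e^{-\kappa n},\qquad\gamma_j-\gamma_{j'}=b_{jj'}\big(1+O(e^{-\kappa n})\big)\partial_{u_1},
\]
with constants $|b_{jj'}|\ge e^{-Bn}$ for all $j\ne j'$.
\end{lem}

We call $(\gamma_j)_j$ a \emph{packet}, and say that it is \emph{good} if these properties hold.

\begin{proof}
Let $\kappa\ll\kappa_1\ll\kappa_0\ll h-d\chi$. Divide the words $s$ of length $n-\lfloor\kappa_1n\rfloor$ into clusters according to three data: the last $\lfloor\kappa_0n\rfloor$ letters, the cell of $\log\vp_s'(z_0)$ of mesh $e^{-\kappa_0n}$, and the cell of $\vp_sz_0\in\KK$ of mesh $e^{-(\chi+2\kappa_0)n}$. There are at most $e^{(d\chi+C\kappa_0)n}$ clusters, with $C$ depending only on $\Phi$. Let $s_1$ be random, and sample $s_2,\dots,s_M$ independently from the conditional law on its cluster. Put $u_j=s_jv$, where $v$ is an independent random word of length $\lfloor\kappa_1n\rfloor$.

Fix $j\ne j'$, and put $E=\vp_{s_j}-\vp_{s_{j'}}$. The following three statements hold outside probability $O(e^{-cn})$, where $c=c(\kappa_0,\kappa_1)$.

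First, the cluster has mass at least $e^{-(d\chi+2C\kappa_0)n}$, and $r_{s_j}\ge e^{-(\chi+\kappa_0)n}$. The two maps then have nearly the same value, derivative and nonlinearity. Integration gives $\|E\|\le r_{s_j}e^{-c_0\kappa_0n}$, with $c_0$ depending only on $\Phi$. Since $\kappa_1\ll\kappa_0$, we get $\|E\circ\vp_v\|_{\Omega_2}\le r_{u_j}e^{-cn}$.

Second, $\|E\circ\vp_v\|\ge2e^{-Bn}$ for a suitable $B$. Indeed, given $u_j$ with a cluster as above, the law of $u_{j'}$ has density at most $e^{(d\chi+3C\kappa_0)n}$ with respect to $p^n$. So Theorem \ref{thm:dual}(b) applies.

Third, $E\circ\vp_v=E(\vp_vz_0)(1+O(e^{-cn}))$ on $\Omega_2$, by Lemma \ref{lem:reg}.

Since $\kappa\ll\kappa_1$, these statements hold for all pairs at once outside probability $O(e^{-\kappa n})$. In that case $\gamma_j-\gamma_{j'}=(1+O(e^{-cn}))(E\circ\vp_v)/\vp_{u_1}'$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:wave}}

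Take $\kappa$ and $B$ from Lemma \ref{lem:packets}, and put $t=B+4$. Choose $\ell$ with $\kappa\ell\ge2t+2$, and $k$ admissible for $\ell$. Then choose
\[
\ep_4\ll\ep_3\ll\ep_2\ll\ep_1\ll\min\{\kappa,1/k\}.
\]
Put $n=\lceil\ep_2^{-1}\log(1/\delta)\rceil$ and $r=e^{-tn}$. Let $N$ be an integer for which $e^{-\chi N}$ is comparable to $r\delta^{-0.7}$. Since $n+N=O(\log(1/\delta))$, it suffices to show that $\|P^{n+N}f\|_1=O(e^{-cn})$.

Let $w\in\Lambda^N$ be random, and write $w|_j$ for its prefix of length $j$. Call $w$ \emph{typical} if $r\delta^{-0.65}\le r_w\le r\delta^{-0.75}$. This fails with probability $O(e^{-cn})$.

\emph{Step 1: passing to a power.} Take $\ell$ independent packets. When all are good, choose $\beta_i$ uniformly from the $i$-th packet. Let $\lambda$ be the law of
\[
\gamma=\beta_1^{-1}\circ\gamma^{(1)}\circ\dots\circ\beta_\ell^{-1}\circ\gamma^{(\ell)},
\]
where the packets and the $\beta_i$ are fixed, and the $\gamma^{(i)}$ are independent and uniform in their packets. If some packet is not good, put $\lambda=0$. Steps 2--4 will show that
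\begin{equation}\label{eq:goal}
\E\Big\|\int\gamma\vp_wf\,d\lambda(\gamma)\Big\|_1=O(e^{-c_1n}),
\end{equation}
where the expectation is over $\lambda$ and $w$, and $c_1>0$ does not depend on $\ep_4$. We first deduce the proposition from this.

Put $F=\sum_{w\in\mathcal G_N}p_w\vp_wf$, where $\mathcal G_N$ comes from Lemma \ref{lem:flat} with $\ep=\ep_4$. Then
\[
\|F\|_1=O(1),\qquad\|F\|_\infty=O(e^{\ep_4N}),\qquad\|P^Nf-F\|_1=O(e^{-cn}).
\]
Using a cutoff, turn each map of a good packet into a diffeomorphism of $\KK$ that is unchanged near $\overline\Omega\cap\KK$ and is $O(e^{-\kappa n})$-close to the identity in $C^1$. It acts unitarily on $L^2(\KK)$, with the square root of the Jacobian as weight. On $L^1$, this action differs from the pushforward by $O(e^{-\kappa n})$ in operator norm. Let $U$ be the average of these unitaries over the packet, with $U=0$ if the packet is not good. Let $A=\E\,U^*U$, which is a positive operator. Then
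\[
\|P^nF\|_1\le\E\|UF\|_1+O(e^{-\kappa n})\le C\langle AF,F\rangle^{1/2}+O(e^{-\kappa n}).
\]
By Jensen's inequality for the spectral measure,
\[
\langle AF,F\rangle^\ell\le\|F\|_2^{2\ell-2}\langle A^\ell F,F\rangle\le C\|F\|_\infty^\ell\|A^\ell F\|_1.
\]
Finally, $\|A^\ell F\|_1$ is at most the left-hand side of \eqref{eq:goal} plus $O(e^{-\kappa n})$. Taking $\ep_4$ small gives the proposition.

\emph{Step 2: the products are separated.} Define decreasing pseudometrics by
\[
d_j(\gamma,\gamma')=\|(\gamma-\gamma')\circ\vp_{w|_j}\|,
\]
and put $j_0=\lfloor\ep_1n\rfloor$. We claim that, outside probability $O(e^{-cn})$ for the packets and $w|_{j_0}$, the $M^\ell$ products defining $\lambda$ have pairwise $d_{j_0}$-distances greater than $r$.

Let $\partial^{(i)}$ be the field $\partial_{u_1}$ of the $i$-th packet. Changing one factor at a time, we see that the difference of two of the products has the form
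\[
\sum_ib_i\partial^{(i)}+O\big(e^{-\kappa n}\max_i|b_i|\big)\quad\text{on }\Omega,\qquad\text{where }\max_i|b_i|\ge e^{-Bn}.
\]
Put $x=\vp_{w|_{j_0}}z_0$. By Lemma \ref{lem:jets}, outside probability $O(e^{-cn})$, each vector $\jet_x^k\partial^{(i)}$ is at distance at least $e^{-\kappa n/(3\ell)}$ from the span of the previous ones. These vectors are bounded, so
\[
\Big|\sum_ib_i\jet_x^k\partial^{(i)}\Big|\ge ce^{-\kappa n/3}\max_i|b_i|.
\]
Hence the $k$-jet at $x$ of the difference has norm at least $e^{-(B+1)n}$. The set $\vp_{w|_{j_0}}(\Omega)$ contains $D(x,e^{-C\ep_1n})$, with $C$ depending only on $\Phi$. The claim now follows from Cauchy's estimates. From here on we fix $\lambda$ and $w|_{j_0}$ with this property.

\emph{Step 3: finding displacements of size $r$.} Choose integers $j_0<j_1<\dots<j_S=N-\lfloor\ep_1n\rfloor$, with gaps at most $\ep_3n$ and with $S=O(1)$. Put
\[
m_s(\gamma)=\lambda\{\gamma':d_{j_s}(\gamma,\gamma')\le r\}.
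\]
By Step 2, $m_0(\gamma)=M^{-\ell}\le e^{-(2t+2)n}$. Every difference $\gamma-\gamma'$ has derivative $O(e^{-\kappa n})$ on $\Omega$. So, if $w$ is typical, it varies by at most $r/2$ on $\vp_{w|_{j_S}}(\Omega)$. Divide the maps $\gamma$ according to their value at one point of this set, using $O(r^{-2})$ cells of diameter $r/2$. This shows that $m_S(\gamma)\ge e^{-(2t+1)n}$ outside a set of $\lambda$-measure $O(e^{-n})$.

Let $\mathcal S_s$ be the set of $\gamma$ for which $s$ is the first index with
\[
m_s(\gamma)\ge e^{n/S}m_{s-1}(\gamma).
\]
This set depends only on $w|_{j_s}$. For typical $w$, the sets $\mathcal S_s$ cover all but $O(e^{-n})$ of the mass of $\lambda$.

Fix $s$ and $w|_{j_s}$, and divide $\mathcal S_s$ into cells as follows. Among the maps not yet used, pick one, $\gamma_Q$, that maximizes $m_{s-1}$. Let $Q$ consist of the unused maps within $d_{j_s}$-distance $2r$ of it, and repeat. Put $m_Q=m_{s-1}(\gamma_Q)$. The closed $d_{j_s}$-balls of radius $r$ about the maps $\gamma_Q$ are disjoint. Hence
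\begin{equation}\label{eq:cells}
\sum_Qm_Q\le e^{-n/S},\qquad m_{s-1}(\gamma)\le m_Q\ \text{ for }\gamma\in Q.
\end{equation}

\emph{Step 4: cancellation in a cell.} Let $\pi$ be the conditional probability, given $w|_{j_s}$, that $w$ is not typical. We claim that
\begin{equation}\label{eq:cell}
\E\Big(1_{\{w\text{ typical}\}}\Big\|\int_Q\gamma\vp_wf\,d\lambda\Big\|_1^2\ \Big|\ w|_{j_s}\Big)\le C\lambda(Q)m_Q+C\lambda(Q)^2(e^{-cn}+\pi).
\end{equation}
Taking square roots, summing over $Q$ with the help of \eqref{eq:cells}, averaging over $w|_{j_s}$ and summing over $s$ then gives \eqref{eq:goal}.

For typical $w$ and $\gamma\in Q$, the function $\tau_\gamma=((\gamma-\gamma_Q)\circ\vp_w)/\vp_w'$ is $O(\delta^{0.65})$ on $\Omega_2$, and
\[
\vp_w^{-1}\circ\gamma_Q^{-1}\circ\gamma\circ\vp_w=\id+\tau_\gamma+O(\delta^{1.3})\quad\text{on }\Omega_1.
\]
So this map pushes $f$ forward to $f(z-\tau_\gamma(z))+O(\delta^{0.3})$. Pushing forward by $\gamma_Q\circ\vp_w$ preserves $L^1$ norms. By the Cauchy--Schwarz inequality and a change of variables, the squared norm in \eqref{eq:cell} is therefore at most
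\[
C\int_Q\int_Q\int_{\Omega\cap\KK}f(z)f\big(z+\tau_\gamma(z)-\tau_{\gamma'}(z)\big)\,dz\,d\lambda(\gamma)\,d\lambda(\gamma')+C\delta^{0.3}\lambda(Q)^2.
\]
By \eqref{eq:cells}, the pairs with $d_{j_{s-1}}(\gamma,\gamma')\le r$ contribute $O(\lambda(Q)m_Q)$.

Fix any other pair, and put $W=\gamma-\gamma'$, $j'=j_s+\lfloor\ep_3n\rfloor$ and $j''=N-\lfloor\ep_1n/2\rfloor$. Let $x=\vp_{w|_{j'}}z_0$. With constants depending only on $\Phi$, there is $\rho\le e^{-c\ep_1n}$ such that
\[
\vp_{w|_{j_{s-1}}}(\Omega)\subset D(x,\rho),\qquad\vp_{w|_{j'}}(\Omega)\supset D(x,\rho e^{-C\ep_3n}).
\]
We have $\|W\|_{D(x,\rho)}>r$ and $\|W\|_{D(x,\rho_0)}\le1$. So the three circles theorem gives
\[
4r\ge d_{j_s}(\gamma,\gamma')\ge d_{j'}(\gamma,\gamma')\ge r\exp(-Ct\ep_3n/\ep_1)\ge r\delta^{0.1}.
\]
Apply Lemma \ref{lem:reg} to $W\circ\vp_{w|_{j_s}}$. Outside conditional probability $O(e^{-cn})$, the function $W\circ\vp_{w|_{j'}}$ is a constant times $1+o(1)$ on $\Omega_2$. In that case, since $j''-j'\ge\ep_1n/3$ and $\ep_2\ll\ep_1$, Cauchy's estimate gives $W=b(1+O(\delta^2))$ on $\vp_{w|_{j''}}(\Omega)$. Here $b=W(\vp_{w|_{j''}}z_0)$ satisfies $r\delta^{0.1}/2\le|b|\le4r$. Thus, for typical $w$,
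\[
\tau_\gamma(z)-\tau_{\gamma'}(z)=b/\vp_w'(z)+O(\delta^2),\qquad\delta^{0.9}\le|b/\vp_w'(z)|\le1.
\]
Now apply Lemma \ref{lem:osc} with $w_1=w|_{j''}$, noting that $N-j''\ge C_0\log(1/\delta)$. For each $z$, the conditional expectation of $1_{\{w\text{ typical}\}}f(z+\tau_\gamma(z)-\tau_{\gamma'}(z))$ given $w|_{j_s}$ is $O(e^{-cn}+\pi)$. This proves \eqref{eq:cell}, and with it the proposition.\qed

\subsection{Completion of the proof of Theorem \ref{thm:main}}

Let $f_0$ be a smooth probability density with compact support in $\Omega\cap\KK$, and put $g=Pf_0-f_0$. Let $\ep$ be small, and put $g_n=\sum_{w\in\mathcal G_n}p_w\vp_wg$, with $\mathcal G_n$ from Lemma \ref{lem:flat}. Then $\|P^ng-g_n\|_1=O(e^{-c(\ep)n})$ and $\|g_n\|_\infty=O(e^{\ep n})$, and $g_n$ is $e^{Cn}$-Lipschitz.

Let $\eta_s$ now be a smooth compactly supported mollifier of width $s$ on $\KK$, and put $\delta_j=2^{-j}\theta^{n/2}$. Each $\vp_wg$ has integral zero and support of diameter $O(\theta^n)$. So $\|g_n*\eta_{\delta_0}\|_1=O(\theta^{n/2})$. For some $J=O(n)$ we also have $\|g_n-g_n*\eta_{\delta_J}\|_1=O(e^{-n})$. The function $\eta_{\delta_{j+1}}-\eta_{\delta_j}$ is the divergence of a field of $L^1$ norm $O(\delta_j)$. Hence $g_n*(\eta_{\delta_{j+1}}-\eta_{\delta_j})$ is $O(e^{\ep n})$ times a $\delta_j$-wave. By Proposition \ref{prop:wave}, for $N\ge Cn$,
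\[
\|P^Ng_n\|_1=O\big(ne^{\ep n}\theta^{cn/2}+\theta^{n/2}+e^{-n}\big),
\]
where $C$ and $c$ do not depend on $\ep$. Taking $\ep$ small, we conclude that $\|P^Ng\|_1=O(e^{-cN})$.

Since $\|P^Ng\|_\infty=O(e^{CN})$, H\"older's inequality shows that $\|P^Ng\|_q$ also decays exponentially for some $q>1$. Therefore $P^Nf_0=f_0+\sum_{j<N}P^jg$ converges in $L^q$. The measures $P^Nf_0\,dz$ converge weakly to $\mu$, so the limit is the density of $\mu$.\qed

\section{Proofs of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
We first check that $\Phi_n=\{\vp_u\}_{u\in\Lambda^n}$ satisfies \ref{M1}--\ref{M3}. It has the same attractor as $\Phi$, which gives \ref{M1}. Suppose that $\psi$ conjugates $\Phi_n$ to M\"obius maps. By the chain rule, the Schwarzian derivative of $\vp_u$ then tends to that of $\psi$ as $|u|\to\infty$ through multiples of $n$. So all the $\psi_\omega$ have the same Schwarzian derivative, contrary to Lemma \ref{lem:rigid}(a). This gives \ref{M2}. Finally, let $d=2$. A curve violating \ref{M3} for $\Phi_n$ would contain $K$. But $\mu$ vanishes on real-analytic curves, by \cite[Proposition 3.1]{FR}, which does not use separation.

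Put $s=s(\Phi)$, and give $u\in\Lambda^n$ a weight proportional to $r_u^s$. Let $h_n$ and $\chi_n$ be the entropy and Lyapunov exponent of this weighted system. There are no exact overlaps and $\sum_ur_u^s=e^{o(n)}$, so $h_n=s\chi_n+o(n)$. Since $\chi_n\ge cn$, we get $h_n/\chi_n\to s$. By Theorem \ref{thm:main}, $K$ supports measures whose dimensions tend to $\min\{d,s\}$. If $s>d$, it supports an absolutely continuous measure. The upper bound $\dim_HK\le\min\{d,s\}$ is standard.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:log}]
For $i\in\{a,b\}$ put $\vp_i(x)=\log(i+x)$, and let $x_i$ be its positive fixed point. These maps form an analytic IFS on $[x_a,x_b]$, which we may rescale to $[0,1]$. Condition \ref{M1} holds since $x_a<x_b$.

The inverse of $\vp_u$ is a nonconstant entire function that omits the value $-i$, where $i$ is the last letter of $u$. By Picard's theorem, $\vp_u$ determines this letter. By induction there are no exact overlaps, and so $h=\log2$.

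The inverse of $\psi_{\dots iii}$ linearizes the entire map $y\mapsto e^y-i$ at its repelling fixed point $x_i$. It therefore extends to an entire function $L_i$, which omits $-i$ and hence is transcendental. If \ref{M2} failed, then, as in the previous proof, we would have $L_a=L_b\circ A$ for a M\"obius map $A$. Since $L_b$ has an essential singularity at infinity, $A$ would be affine. Then $L_a$ would omit both $-a$ and $-b$, contrary to Picard's theorem.

Finally, $\chi\le\log(b+x_b)=x_b$. Since $e^{x_b}-x_b=b<2-\log2$, we have $x_b<\log2$. Thus $h>\chi$, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
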